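\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\medskip}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\head}[1]{\medskip\noindent{\bf #1} }
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}

\begin{document}
\title{The $L^2$ Curvature Estimate And The Hardy Inequality Along The Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent 1. Introduction\\
2. The entropy and the curvature radius\\
3. The regions of small scalar curvature\\
4. The neck estimate\\
5. The $L^2$ curvature estimate along the Ricci flow\\
6. The Hardy inequality along the Ricci flow\\
Appendix A. The convergence of time slices\\
Appendix B. The refined Kato inequality

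\section{Introduction}

Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed connected manifold $M$ of dimension $n\ge4$, starting from $g_0$. Fix $0<\tau\le t<T$. Choose $Y$ such that $g_0$ satisfies the logarithmic Sobolev inequality
\begin{equation}\label{LS}
\int_M u^2\ln u^2\,dvol\le t\int_M(4|\nabla u|^2+Ru^2)\,dvol-\frac n2\ln(4\pi t)-n+Y
\end{equation}
whenever $\int_Mu^2dvol=1$. By [Ye, Theorem A], $Y$ can be taken to depend only on $n$, upper bounds for $t$ and the Sobolev constant of $g_0$, and lower bounds for the volume and the scalar curvature of $g_0$.

The {\it curvature radius} $\rho(x)$ is the supremum of the $r\le\frac12\sqrt\tau$ such that $|Rm|\le r^{-2}$ on $B_{g(t)}(x,r)\times[t-r^2,t]$. We write $R^+=\max\{R,0\}$. In the following theorems the metric is $g(t)$.

\head{Theorem A} {\it For each $q>2$ there is a constant $C=C(n,Y,q)$ such that
\begin{equation}\label{A}
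\int_M|Rm|^2dvol+\sup_{s>0}\frac{vol\{\rho\le s\}}{s^4}\le C\tau^{q-2}\int_M\Big(R^++\frac1\tau\Big)^qdvol.
\end{equation}}

Thus the scalar curvature of a time slice bounds the $L^2$ norm of its whole curvature tensor, in every dimension. No curvature bound is assumed, and the scalar curvature enters at the time $t$ only. If it is bounded at that time, the estimate holds on all small scales.

\head{Theorem B} {\it Assume that $R\le K/\tau$ at the time $t$. There is a constant $C=C(n,Y,K)$ such that each geodesic ball $B$ of radius $r\le\frac14\sqrt\tau$ satisfies
\begin{equation}\label{B}
\int_B|Rm|^2dvol+\sup_{s>0}\frac{vol(B\cap\{\rho\le s\})}{s^4}\le Cr^{n-4}.
\end{equation}}

\head{Corollary} {\it Assume that $T<\infty$ and that the scalar curvature stays bounded, or just bounded in $L^q$ for some $q>2$. Then $\sup_{t<T}\int_M|Rm|^2dvol<\infty$.}

\medskip
For bounded scalar curvature and $n=4$, the Corollary is due to Simon [S] and Bamler--Zhang [BZ], who use the Chern--Gauss--Bonnet formula. In higher dimensions Bamler [B4] obtained an $L^{2-\epsilon}$ bound from a scalar curvature bound on space-time. The Corollary reaches the exponent $2$. By the recent preprints [O1] and [O2], flows with bounded scalar curvature extend smoothly if $n=4$, but can become singular if $n$ is large. The Corollary applies to these singular flows. By Perelman's scalar curvature bound [ST], Theorem B also holds uniformly for $t\ge1$ along the normalized K\"ahler--Ricci flow on a Fano manifold. There it improves the exponent $4-\epsilon$ in the volume estimates of [CW] and [B4] to $4$.

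For Einstein metrics, Theorem B reduces to the $L^2$ estimate conjectured by Cheeger--Naber [CN2] and proved by Jiang--Naber [JN]. The theorem of [JN] requires a two-sided Ricci bound, which our time slices do not have. We do not use it, and we obtain a new proof of its closed Einstein case.

Ye [Ye] and Zhang [Z] showed that the quadratic form of $-\Delta+\frac R4$, up to an $L^2$ term, controls the $L^{2n/(n-2)}$ norm along the flow. Our next result shows that it also controls the curvature tensor.

\head{Theorem C} {\it For each $1\le p<4$ there is a constant $C=C(n,Y,p)$ such that all $u\in W^{1,p}(M)$ satisfy
\begin{equation}\label{C}
\int_M|Rm|^{\frac p2}|u|^p\le\int_M\frac{|u|^p}{\rho^p}\le C\int_M\Big(|\nabla u|^p+\Big(R^++\frac1\tau\Big)^{\frac p2}|u|^p\Big).
\end{equation}}

\head{Theorem D} {\it Assume that the lowest eigenvalue $\lambda_0$ of $-\Delta+\frac R4$ for $g_0$ is positive, and let $t_0>0$. For all $t\in[t_0,T)$ and $u\in W^{1,2}(M)$ we have
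\begin{equation}\label{D}
\int_M|Rm|u^2dvol\le A\int_M\Big(|\nabla u|^2+\frac R4u^2\Big)dvol,
\end{equation}
where $A$ depends only on $n$, $t_0$, $\lambda_0$ and the bounds for $g_0$ listed after (\ref{LS}).}

\medskip
The geometry is bounded on the scale $\rho$, so $\|u\|_{2n/(n-2)}^2\le C\int_M(|\nabla u|^2+\rho^{-2}u^2)$. Hence, away from the initial time, the case $p=2$ of (\ref{C}) strengthens the Sobolev inequality of [Ye]. The choice $u=1$ bounds $\int|Rm|^q$ by $C\int(R^++1/\tau)^q$ for $\frac12\le q<2$. Without a curvature assumption, $L^q$ bounds in this range were known after integration in time [B3].

The exponents $2$ and $4$ on the left of (\ref{A}), and the range $p<4$ in (\ref{C}), are optimal. This is seen from the product of a flat torus with Ricci flat Kummer surfaces which degenerate to $T^4/{\bf Z}_2$. The shrinking sphere shows that (\ref{A}) fails for $q<2$. We do not know whether it holds for $q=2$.

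The deep input to our proofs is Bamler's theory [B1], [B2], [B3]. Neck regions and the induction on a monotone quantity come from [JN]. The main new step is Section 4, which replaces the analysis of harmonic splitting maps in [JN]. Averaging the affine holonomy of a neck produces a vector field whose flux measures the size of the high curvature set, and whose divergence is of the order of the curvature. The refined Kato inequality of Bando--Kasue--Nakajima [BKN] makes this error summable over all scales. Affine holonomy is a familiar tool for almost flat manifolds [BK], and Section 6 follows the usual scheme for Hardy inequalities off thin sets, cf.\ [KZ].

\section{The entropy and the curvature radius}

All statements are scaling invariant. We rescale so that $\tau=4$ and move the given time to $0$. We then have a flow on $M\times[-4,0]$, which we call {\it normalized}. The maximum principle gives $R\ge-n$ on $M\times[-2,0]$. Quantities without a time refer to $g=g(0)$, and we omit the volume form. Unless we say otherwise, $c$ and $C$ are positive constants depending only on $n$ and $Y$.

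Let $\nu_{x;t}=(4\pi|t|)^{-n/2}e^{-f}dvol_{g(t)}$ be the conjugate heat kernel measure based at $(x,0)$. The negative of the pointed Nash entropy is
\[
\Phi(x,r)=\frac n2-\int_Mf\,d\nu_{x;-r^2},\qquad0<r\le1.
\]
Let $D_s(x,y)$ be the $L^1$ Wasserstein distance of $\nu_{x;-s^2}$ and $\nu_{y;-s^2}$ with respect to $g(-s^2)$. It is nonincreasing in $s$ and tends to the $g$-distance as $s\to0$ [B1]. Hence
\begin{equation}\label{d}
d(x,y)=\inf_{0<s\le1}\big(2\sqrt{2n}\,s+D_s(x,y)\big)
\end{equation}
is a distance which does not exceed the $g$-distance. Similar notions appear in [B1] and [FL]. {\it From now on $B(x,r)$ denotes the $d$-ball.} It contains the geodesic ball $B_g(x,r)$.

\begin{lem}\label{basic} The following holds for $r\le1$.\\
1) $\Phi(x,r)$ is nondecreasing in $r$, lies in $[0,Y]$, and $|\Phi(x,r)-\Phi(y,r)|\le Cd(x,y)/r$.\\
2) $vol\,B(x,r)\le Cr^n$.\\
3) There is $\epsilon_0=\epsilon_0(n)>0$ such that $\Phi(x,r)\le\epsilon_0$ implies $\rho(x)\ge\epsilon_0r$. Conversely, $\Phi(x,c\rho(x))\le\epsilon_0/2$.\\
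4) $\rho$ is $1$-Lipschitz for $g$, the injectivity radius is at least $c\rho$, and $|\nabla^kRm|\le C_k\rho^{-2-k}$.\\
5) $\rho(y)\le C(\rho(x)+d(x,y))$.
\end{lem}
\Pf The bound $\Phi\le Y$ follows from (\ref{LS}) and Perelman's monotonicity formula [P]. The rest of 1) is in [B1, Section 5]. For the Lipschitz bound one compares the entropies through the time $-s^2$, with $s$ almost optimal in (\ref{d}). Since $B(x,r)\subset\{D_r(x,\cdot)<r\}$, 2) is the volume bound for $P^*$-parabolic neighborhoods [B1, Section 9]. Part 3) is the $\epsilon$-regularity theorem and its converse [B1, Section 10]. Part 4) follows from the definition of $\rho$, noncollapsing [B1, Section 6] and Shi's estimates. Finally, if $d(x,y)/\rho(y)$ is small, then 1) and 3) give $\Phi(x,c\rho(y))\le\epsilon_0$, so $\rho(x)\ge c\epsilon_0\rho(y)$. This proves 5). \qed

\begin{lem}\label{ric} For $k=0,1,2$ we have $|\nabla^kRic|\le C\rho^{-2-k}\big(\rho^2(R+n)\big)^{1/8}$.
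\end{lem}
\Pf Fix $x$, put $\epsilon=\rho(x)^2(R(x)+n)$, and rescale so that $\rho(x)=1$. By Lemma \ref{basic} we may assume that $\epsilon$ is small. We have
\begin{equation}\label{scal}
\frac d{dt}\int_MR\,d\nu_{x;t}=2\int_M|Ric|^2d\nu_{x;t},
\end{equation}
so $\int_{-1}^0\int_M|Ric|^2d\nu_{x;t}dt\le\epsilon$. The geometry near $(x,0)$ is bounded. Hence, for small $h$, the density of $\nu_{x;t}$ is at least $ch^{-n}$ on $B_g(x,h)\times[-h^2,-h^2/2]$. The mean of $|Ric|^2$ over this cylinder is therefore at most $C\epsilon h^{-2}$. On the cylinder, $Ric$ differs by $O(h^3)$ from its Taylor polynomial at $(x,0)$ of parabolic degree $2$. All norms on such polynomials are equivalent, so $h^k|\nabla^kRic|(x)\le C(\sqrt\epsilon\,h^{-1}+h^3)$. Take $h=\epsilon^{1/8}$. \qed

\section{The regions of small scalar curvature}

Take normalized flows with the same $n$ and $Y$, and rescale them parabolically by factors tending to infinity. The functions $d$, $\rho$ and $\Phi$ are rescaled accordingly. We call the resulting pointed flows $(M_i,g_i(t),x_i)$ a {\it static sequence} if $\limsup R(x_i,0)\le0$ after the rescaling.

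Bamler's theory describes the limit of such a sequence at negative times. We need the following description of the final time slices, which is deduced from it in Appendix A.

\begin{theo}\label{limit} Along a subsequence of a static sequence, $(M_i,d_i,x_i)$ converges in the pointed Gromov--Hausdorff sense to a proper length space $X$. This space is the completion of a connected Ricci flat $n$-manifold $(\cR,g_X)$. Let $\rho_X(y)$ be the supremum of the $r$ such that $B(y,r)\subset\cR$ and $|Rm|\le r^{-2}$ on $B(y,r)$, with $\rho_X=0$ off $\cR$.\\
1) For $y\in X$, $0<s\le r$ and $\epsilon>0$ we have $cr^n\le vol\,B(y,r)\le Cr^n$ and
\[
vol(B(y,r)\cap\{\rho_X\le s\})\le C(n,Y,\epsilon)(s/r)^{4-\epsilon}r^n.
\]
In particular, $X\setminus\cR$ has Minkowski dimension at most $n-4$.\\
2) There are open sets exhausting $\cR$ and embeddings $\psi_i$ of these into $M_i$, such that $\psi_i^*g_i(0)\to g_X$ smoothly and $\psi_i(z)\to z$ for $z\in\cR$.\\
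3) If $y_i\to y$, then $\rho(y_i)\to\rho_X(y)$. If moreover $y\in\cR$, then $y_i=\psi_i(z_i)$ for large $i$, with $z_i\to y$.\\
4) If $y_i\to y$ and $\Phi(y_i,r)\to E$ for every $r>0$, then $X$ is a metric cone with vertex $y$, and its volume ratio is $e^{-E}$.
\end{theo}

\begin{lem}\label{vol} There is $\delta_1=\delta_1(n,Y)>0$ such that $vol\,B(x,r)\ge cr^n$ whenever $r\le\delta_1$ and $B(x,r)$ contains a point with $R\le\delta_1r^{-2}$.
\end{lem}
\Pf Counterexamples with $\delta_1,c\to0$, rescaled to $r=1$, would give a static sequence violating 1) and 2) of Theorem \ref{limit}. \qed

\section{The neck estimate}

Fix $0<\alpha\le\frac12$. We call a point $x$ {\it tame} if $R(x)\le\rho(x)^{\alpha-2}$. A {\it scale} is a number $2^{-k}$ with $k\ge0$ an integer. For a scale $h$ we put $M_h=\{h/2<\rho\le h\}$. We use the measure $d\lambda=\rho^{-4}dvol$.

Our models are the flat cones ${\bf R}^{n-4}\times{\bf R}^4/\Gamma$, where $\Gamma\subset O(4)$ acts freely on $S^3$ and $1<|\Gamma|\le e^Y$. There are finitely many up to isometry. Let $b_0$ be the distance to the axis ${\bf R}^{n-4}\times\{0\}$.

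\head{Definition} A pair $(y,r)$ is a {\it $\delta$-neck} if, after rescaling $r$ to $1$, there is an embedding $\psi$ of the subset $\{|z|\le2/\delta,\ b_0\ge\delta\}$ of a model into $M$ such that\\
(a) $\psi^*g$ is $\delta$-close to the flat metric in $C^{[1/\delta]}$;\\
(b) $|\rho\circ\psi-b_0|\le\delta$ and $|d(y,\psi(z))-|z||\le\delta$;\\
(c) the points of $B(y,1/\delta)$ with $\rho\ge2\delta$ lie in the image of $\psi$, and the others lie within $d$-distance $3\delta$ of $\psi(\{b_0=\delta\})$;\\
(d) all points of the image are tame.

\medskip
In this section $\delta$ is small, and $o(1)$ denotes a quantity which tends to zero with $\delta$, uniformly for fixed $n,Y,\alpha$. Let $\cN$ be the set of all $x$ for which there is a $\delta$-neck $(y,r)$ with $\rho(x)>r/200$ and $d(x,y)<1000r$. On $\cN$ we have $\rho^2|Rm|=o(1)$.

Let $\gamma=\gamma(n)\in(0,\frac12)$ be the constant of Lemma \ref{kato}, and set $a=1-\gamma$. We measure the curvature near $x$ by
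\[
\kappa(x)=\rho(x)^{-n}\int_{U(x)}(\rho^2|Rm|)^a,\qquad U(x)=B_g(x,10\rho(x))\cap\{\rho\ge\rho(x)/3\}.
\]

\begin{lem}\label{field} There is a smooth vector field $V$ on $\cN$ whose length $b=|V|$ satisfies
\begin{equation}\label{b}
b=(1+o(1))\rho,\qquad|\nabla b-V/b|=o(1),\qquad b\,\Delta b=3+o(1),
\end{equation}
\begin{equation}\label{div}
|\mathrm{div}(b^{-4}V)|\le C\kappa\rho^{-4}.
\end{equation}
\end{lem}
\Pf Let $x\in\cN$ and rescale so that $\rho(x)=1$. In a neck chart around $x$, let $A_x$ be the set where $0.4\le b_0\le4$ and the axial coordinate is within $3$ of that of $x$. Then $A_x\subset U(x)$ and $\pi_1(A_x)=\Gamma$.

Put $m=\max_{A_x}|Rm|\le1$. All derivatives of $Rm$ are bounded on $A_x$. Interpolation between $L^1$ and $C^k$ gives
\[
m^{1+n/k}\le C\int_{A_x}|Rm|\le Cm^{1-a}\kappa(x).
\]
Fixing $k\ge n/\gamma$, we obtain $m\le C\kappa(x)$.

The connection $D_\xi(v,s)=(\nabla_\xi v+s\xi,\xi s)$ on $TM\oplus{\bf R}$ has curvature $Rm\oplus0$. Its holonomy along a loop at $x$ acts on the hyperplane $\{s=1\}$ as a rigid motion of $T_xM$. Call a loop at $x$ {\it short} if it has length at most $4\rho(x)$ and stays in $\{\rho\ge\rho(x)/2\}$. Short loops lie in $A_x$ and represent all elements of $\Gamma$. Two loops of bounded length which are homotopic in $A_x$ are joined there by a homotopy of bounded area. Their holonomies thus differ by $O(\kappa)$.

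Choose a short loop for each $\omega\in\Gamma$, and write its holonomy as $H_\omega(v)=L_\omega v+c_\omega$. Then $H_\omega H_{\omega'}=H_{\omega\omega'}+O(\kappa)$. Define
\[
V=-\frac1{|\Gamma|}\sum_\omega c_\omega,\qquad P=I-\frac1{|\Gamma|}\sum_\omega L_\omega.
\]
In the model, $V=b_0\nabla b_0$ and $P$ is the projection to the four directions normal to the axis. Averaging the product rule over $\omega$ and $\omega'$ gives $P^2=P+O(\kappa)$ and $PV=V+O(\kappa)$. Since $P$ is close to its model, it follows that $\mathrm{tr}\,P=4+O(\kappa)$.

Extend $V$ and $P$ to $B_g(x,1/100)$ by conjugating the loops with radial geodesics. If we start from shortest representatives in the model link through $x$, the loops remain short. The $H_\omega$ are then $D$-parallel up to $O(\kappa)$. This gives $\nabla c_\omega=L_\omega-I+O(\kappa)$, that is, $\nabla V=P+O(\kappa)$. Hence
\begin{equation}\label{local}
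\mathrm{div}\,V=4+O(\kappa),\qquad\nabla_VV=V+O(\kappa).
\end{equation}
At each point of the ball these errors are controlled by the value of $\kappa$ at that point. This local field is also $o(1)$-close to $b_0\nabla b_0$ in $C^4$.

The holonomies of all short loops at a point form $|\Gamma|$ clusters of diameter $O(\kappa)$. The clusters are a definite distance apart, because $\Gamma$ acts faithfully. They do not depend on a chart. Hence any two of our local fields differ by $O(\kappa)$ where both are defined. By interpolation they are $o(1)$-close in $C^3$ on the overlaps of the balls of half the radius.

We patch the local fields by a partition of unity of bounded multiplicity on the scale $\rho$. This preserves (\ref{local}) and the closeness to the model, which gives (\ref{b}). Finally,
\[
\mathrm{div}(b^{-4}V)=b^{-4}\big(\mathrm{div}\,V-4b^{-2}\langle\nabla_VV,V\rangle\big),
\]
so (\ref{div}) follows from (\ref{local}). \qed

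\begin{lem}\label{sub} Put $\beta=\alpha/8$ and $v=(|Rm|^2+b^{2\beta-4})^{a/2}$. On $\cN$ we have
\begin{equation}\label{v}
\Delta v\ge-o(1)b^{-2}v-Cb^{a(\beta-2)-2}.
\end{equation}
\end{lem}
\Pf Write $e=b^{\beta-2}$ and $\Theta^2=|Rm|^2+e^2$. The points of $\cN$ are tame, so Lemma \ref{ric} gives $|\nabla^kRic|\le Ceb^{-k}$ for $k\le2$. The second Bianchi identity gives $|\Delta Rm|\le C(|\nabla^2Ric|+|Rm|^2)$. Using (\ref{b}) and Lemma \ref{kato} we obtain
\begin{align*}
\tfrac12\Delta\Theta^2&\ge|\nabla Rm|^2-C|Rm|^3-C\Theta eb^{-2},\\
|\nabla\Theta|^2&\le(1-\gamma)|\nabla Rm|^2+Ce^2b^{-2}.
\end{align*}
Now $\Delta v=a\Theta^{a-2}\big(\frac12\Delta\Theta^2-(1+\gamma)|\nabla\Theta|^2\big)$ and $\Theta\ge e$. Hence $\Delta v\ge-C|Rm|v-Ce^ab^{-2}$. \qed

We can now prove the central estimate. Set $L=2^{15}$ and $\ell=10^{-3}$.

\begin{theo}\label{neck} There is $\delta=\delta(n,Y,\alpha)>0$ with the following property. Let $r\le\delta$ be a scale and $\emptyset\ne\cC\subset B(x_0,r)$. Let numbers $s_y\le r$ be given for $y\in\cC$, with $\inf s_y>0$. Assume that $(y,r')$ is a $\delta$-neck for each $y\in\cC$ and each scale $r'\in(s_y,Lr]$. Put
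\[
\sigma(x)=\inf_{y\in\cC}(s_y+\ell d(x,y)),\qquad\Omega=B(x_0,100r)\cap\{\rho>\sigma/100\}.
\]
1) If points $x_j\in B(x_0,2r)$ satisfy $\rho(x_j)\le10\sigma(x_j)$, and the balls $B(x_j,\sigma(x_j)/2)$ are disjoint, then $\sum_j\sigma(x_j)^{n-4}\le Cr^{n-4}$.\\
2) For every scale $h$ we have $\int_\Omega|Rm|^2+\lambda(\Omega\cap M_h)\le Cr^{n-4}$.
\end{theo}
\Pf The function $\sigma$ is $\ell$-Lipschitz for $d$, hence for $g$. A neck $(y,2r)$ shows that $\rho\le102r$ on $B(x_0,100r)$ and $\rho\le5r$ on $B(x_0,3r)$. For $x\in\Omega$ there is $y\in\cC$ with $s_y+\ell d(x,y)<100\rho(x)$. The neck $(y,r')$ with $100\rho(x)\le r'<200\rho(x)$ shows that $x\in\cN$. Outside $B(x_0,2r)$ we have $\sigma\ge\ell r$, so Lemma \ref{basic} gives
\begin{equation}\label{outer}
\lambda(\Omega\setminus B(x_0,2r))\le Cr^{n-4}.
\end{equation}
For real $h\ge0$ put $\sigma_h=\max\{\sigma,h\}$, and define the finite number
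\[
\cM=r^{n-4}+\sup_{h\ge0}\lambda(\Omega\cap\{\sigma_h<b<2\sigma_h\}).
\]

\head{Part 1} Let $x_j$ be as in 1), and write $\sigma_j=\sigma(x_j)$. There is a $\delta$-neck $(y,r')$ with $2\sigma_j\le r'<4\sigma_j$ and $d(x_j,y)<1000r'$. In its chart, $x_j$ is within $o(1)\sigma_j$ of a point with $b_0\le11\sigma_j$. In particular, $vol\,B(x_j,\sigma_j/2)\ge c\sigma_j^n$. Move this point radially until $b_0=\frac32\sigma_j$. The geodesic ball of radius $\sigma_j/10$ about the new point lies in
\[
B(x_j,11\sigma_j)\cap\Omega\cap\{\sigma<b<2\sigma\}
\]
and has $\lambda$-measure at least $c\sigma_j^{n-4}$.

Balls $B(x_j,11\sigma_j)$ which meet have comparable radii. By the two volume bounds they have bounded multiplicity. Hence
\begin{equation}\label{pack}
\sum_j\sigma_j^{n-4}\le C\cM.
\end{equation}
For a maximal family, the balls $B(x_j,2\sigma_j)$ cover $B(x_0,2r)\cap\{\rho\le10\sigma\}$. Together with (\ref{outer}) this gives the first of the inequalities
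\begin{equation}\label{layers}
\lambda(\Omega\cap\{\rho\le10\sigma\})\le C\cM,\qquad\lambda(\Omega\cap M_h)\le C\cM.
\end{equation}
The second follows from the first, because $\Omega\cap M_h\cap\{\rho>10\sigma\}$ is covered by a bounded number of the sets in the definition of $\cM$.

\head{Part 2} We claim that
\begin{equation}\label{J}
\int_\Omega(\rho^2|Rm|)^ad\lambda\le o(1)\cM.
\end{equation}
By mollifying on the scale $\rho$ we find a smooth $0\le\xi\le1$ with $\rho|\nabla\xi|+\rho^2|\nabla^2\xi|\le C$, which equals $1$ on $B(x_0,2r)\cap\{\rho\ge\sigma/10\}$ and is supported in $B(x_0,3r)\cap\{\rho\ge\sigma/20\}$. By (\ref{b}),
\[
\Delta b^{-2\gamma}=-(4\gamma a+o(1))b^{-2\gamma-2}.
\]
Multiply (\ref{v}) by $\xi b^{-2\gamma}$, integrate by parts twice, and absorb the $o(1)$ terms. Since $a+\gamma=1$, we get
\[
\int\xi\,b^{2a}v\,d\lambda\le C\int_{\mathrm{supp}\,\nabla\xi}b^{2a}v\,d\lambda+C\int_\Omega\rho^{a\beta}d\lambda.
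\]
We have $b^{2a}v=o(1)$ on $\Omega$. So the first term on the right is $o(1)\cM$ by (\ref{outer}) and (\ref{layers}). Summing over the sets $M_h$, we see from (\ref{layers}) that the second term is at most $C(n,Y,\alpha)r^{a\beta}\cM=o(1)\cM$. The part of $\Omega$ where $\xi\ne1$ also has $\lambda$-measure at most $C\cM$. This proves (\ref{J}).

\head{Part 3} Fix $h\ge0$. On $\Omega$ let $\chi$ be the function $b/\sigma_h-1$, truncated to take values in $[0,1]$, and set $\chi=0$ elsewhere. Let $0\le\phi\le1$ equal $1$ on $B(x_0,2r)$ and vanish outside $B(x_0,3r)$, with $|\nabla\phi|\le1/r$. Then $\phi\chi$ is Lipschitz with compact support in $\Omega$. Almost everywhere on $\{\sigma_h<b<2\sigma_h\}$ we have
\[
\langle V,\nabla\chi\rangle=\frac b{\sigma_h}\Big(\frac{\langle V,\nabla b\rangle}b-\frac{\langle V,\nabla\sigma_h\rangle}{\sigma_h}\Big)\ge1-o(1)-2\ell\ge\frac12,
\]
and $\nabla\chi=0$ almost everywhere on the rest of $\Omega$. We apply the divergence theorem to $\phi\chi b^{-4}V$. By (\ref{div}) and (\ref{outer}),
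\[
\lambda(\Omega\cap\{\sigma_h<b<2\sigma_h\})\le Cr^{n-4}+C\int\phi\chi\kappa\,d\lambda.
\]
If $\phi\chi(x)\ne0$, then $U(x)\subset\Omega$, and $\rho$ is comparable to $\rho(x)$ on $U(x)$. By Fubini's theorem and the upper volume bound, the last integral is at most $C$ times the left side of (\ref{J}). Taking the supremum over $h$ gives $\cM\le Cr^{n-4}+o(1)\cM$.

For small $\delta$ we conclude that $\cM\le Cr^{n-4}$. The theorem now follows from (\ref{pack}), (\ref{layers}) and (\ref{J}), since $\rho^2|Rm|\le1$. \qed

\section{The $L^2$ curvature estimate along the Ricci flow}

We keep $\alpha$ fixed. Call a pair $(x,r)$ {\it good} if\\
(i) $B(x,r)$ contains a point with $R\le r^{\alpha-2}$, and\\
(ii) all points of $B(x,r^{1-\alpha})$ with $\rho\ge r^{1+\alpha}$ are tame.

Let $G_r$ be the set of all $x$ such that $(x,r')$ is good for every scale $r'$ with $\rho(x)\le r'\le r$. These sets decrease as $r$ increases, and $G_r=M$ for $r<\min\rho$. If $r^\alpha\le\delta_1$, then Lemmas \ref{basic} and \ref{vol} give
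\begin{equation}\label{doubling}
c(r')^n\le vol\,B(x,r')\le C(r')^n\qquad\mbox{for }x\in G_r,\ r'\le r.
\end{equation}
Thus the part of $G_r$ in a ball of radius $r''\in[r',\frac12]$ can be covered by $C(r''/r')^n$ balls of radius $r'$.

Given $E\ge\epsilon_0$, we say that $y$ is {\it $\eta$-pinched at $r$} if $|\Phi(y,r')-E|\le\eta$ for $\eta r\le r'\le r/\eta$. For $\eta<\epsilon_0/2$, Lemma \ref{basic} then gives
\begin{equation}\label{small}
\rho(y)\le C\eta r.
\end{equation}

\begin{lem}\label{dich} Given $E\ge\epsilon_0$ and $\delta,\theta\in(0,1)$, the following holds for all sufficiently small $\eta$. Assume that $r\le\eta^2$, that $(y,r)$ is good, and that $y$ is $\eta$-pinched at $r$. Then either $(y,r)$ is a $\delta$-neck, or the points of $B(y,4r)$ which are $\eta$-pinched at $r$ can be covered by $C\theta^{5-n}$ balls of radius $\theta r$.
\end{lem}
\Pf Take counterexamples with $\eta_i\to0$ and rescale $r_i$ to $1$. By (i) we obtain a static sequence, and we may assume that $y_i\to y\in X$. By Theorem \ref{limit}, $X$ is a cone, and every limit of pinched points is a vertex. By the cone splitting principle [CN1], $X={\bf R}^k\times C(\Sigma)$, where ${\bf R}^k\times\{o\}$ is the set of all vertices.

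The point $y$ is singular by (\ref{small}). The singular set is invariant under translations and dilations and has dimension at most $n-4$. Hence $k\le n-4$. If $k\le n-5$, the second alternative holds for large $i$.

If $k=n-4$, a singular point off the axis would generate a singular set of dimension $n-3$. So $\Sigma$ is a closed connected $3$-manifold with $Ric=2g_\Sigma$. Thus $\Sigma=S^3/\Gamma$ with $|\Gamma|=e^E$, the space $X$ is a model, and $\rho_X=b_0$. For large $i$, Theorem \ref{limit} gives the neck properties (a)--(c), and (ii) gives (d). Both cases contradict the choice of the sequence. \qed

Fix a scale $h$, and put $w=|Rm|^2+\rho^{-4}{\bf1}_{M_h}$. No constant below depends on $h$.

\begin{theo}\label{morrey} There are $r_0,C_0>0$, depending only on $n,Y,\alpha$, such that $\int_{G_r\cap B(x,r)}w\le C_0r^{n-4}$ for all $x$ and all scales $r\le r_0$.
\end{theo}
\Pf Let ${\mathcal P}(E)$ be the same assertion with $G_r$ replaced by $G_r\cap\{\Phi(\cdot,r)\le E\}$, and with constants which may also depend on $E$. Lemma \ref{basic} gives ${\mathcal P}(\epsilon_0)$, and we want ${\mathcal P}(Y)$. Suppose that the values for which ${\mathcal P}$ holds have a finite supremum $E$. We obtain a contradiction by proving ${\mathcal P}(E+\eta)$ for some $\eta>0$.

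Take $\delta$ from Theorem \ref{neck}. A scale $\theta\le1/L$ will be chosen below in terms of $n$ and $Y$ alone. Then we take a small scale $\eta\le\delta$ as in Lemma \ref{dich}. We write $C'$ for constants which may also depend on $\eta$ and on the constants in ${\mathcal P}(E-\eta)$.

\head{Part 1} Let $\bar r\le\eta$ be a scale which is small enough for ${\mathcal P}(E-\eta)$ and (\ref{doubling}). Put $Z=G_{\bar r}\cap\{\Phi(\cdot,\bar r)\le E+\eta\}$ and
\[
S=\sup\Big\{r^{4-n}\int_{Z\cap B(x,r)}w:\ x\in M,\ r\le\eta\bar r/L\mbox{ a scale}\Big\}.
\]
Since $w$ is bounded, $S<\infty$. By (\ref{doubling}) it suffices to show that $S\le C'$.

For $y\in Z$ let $m(y)$ be the smallest scale $r'$ with $\Phi(y,\eta r')\ge E-\eta$, or $\infty$ if there is none. By Lemma \ref{basic}, $\inf m>0$. Covering by balls of radius $\eta r'$ and using ${\mathcal P}(E-\eta)$, we get
\begin{equation}\label{drop}
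\int_{Z\cap B(x,8r')\cap\{m>r'\}}w\le C'(r')^{n-4}
\end{equation}
for all $x$ and all scales $r'\le\bar r$.

If $m(y)\le r'\le\eta\bar r$, then $y$ is $\eta$-pinched at $r'$. By (\ref{small}) and the definition of $G_{\bar r}$, the pair $(y,r')$ is good. If this pair is not a $\delta$-neck, then Lemma \ref{dich} and (\ref{drop}) give
\begin{equation}\label{thin}
\int_{Z\cap B(y,4r')}w\le(C'+C\theta S)(r')^{n-4}.
\end{equation}

\head{Part 2} Fix a ball $B(x_0,r)$ as in the definition of $S$, and put $\cC=Z\cap B(x_0,r)\cap\{m\le r\}$. We claim that
\begin{equation}\label{claim}
\int_{\cC}w\le(C'+C\theta S)r^{n-4}.
\end{equation}
Together with (\ref{drop}) this gives $S\le C'+C\theta S$. Choosing $\theta$ with $C\theta\le\frac12$ then finishes the proof.

We may assume that $\cC\ne\emptyset$. Call $B(y,r')$ {\it exceptional} if $y\in\cC$, $r'\in[m(y),Lr]$ is a scale, and $(y,r')$ is not a $\delta$-neck. If some exceptional ball has radius at least $r$, then (\ref{claim}) follows from (\ref{thin}). Otherwise let $s_y$ be the maximum of $m(y)$ and the radii of the exceptional balls containing $y$. Theorem \ref{neck} applies to these data. We divide $\cC$ into three parts.

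{\it The points which lie in an exceptional ball.} Call an exceptional ball maximal if its center lies in no exceptional ball of larger radius. Passing repeatedly to a larger ball containing the center, we see that each of our points lies in the double of a maximal ball. By Vitali's argument there are disjoint maximal balls $B(y_j,r_j)$ such that the $B(y_j,4r_j)$ cover all these points.

We have $s_{y_j}=r_j$, and $s_y\ge r_j$ on $\cC\cap B(y_j,r_j)$. Hence $\ell r_j\le\sigma(y_j)\le r_j$. For small $\eta$, (\ref{small}) gives $\rho(y_j)\le\sigma(y_j)$. Theorem \ref{neck} now yields $\sum r_j^{n-4}\le Cr^{n-4}$. By (\ref{thin}), this part contributes at most $(C'+C\theta S)r^{n-4}$.

{\it The remaining points with $\rho\le10\sigma$.} They satisfy $m(y)=s_y\ge\sigma(y)$. Choose a maximal disjoint family of balls $B(x_j,\sigma(x_j)/2)$ centered at such points. Each such point lies in some $B(x_j,2\sigma(x_j))$, and there $m>\sigma(x_j)/2$. By (\ref{drop}) and Theorem \ref{neck}, this part contributes at most $C'\sum\sigma(x_j)^{n-4}\le C'r^{n-4}$.

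{\it The remaining points with $\rho>10\sigma$.} They lie in $\Omega$, and contribute at most $Cr^{n-4}$ by Theorem \ref{neck}. This proves (\ref{claim}). \qed

\head{Proof of Theorem A}

Here constants may depend on $q$. We fix $\alpha=\alpha(n,q)$ below, and take $r_0$ to be a small scale. The manifold is the union of $G_{r_0}$ and the sets $G_r\setminus G_{2r}$ for scales $r<r_0$. By (\ref{doubling}) and Theorem \ref{morrey}, $\int_{G_{r_0}}w\le C\,vol(M)$.

Let $x_1,\dots,x_N$ be a maximal $r$-separated subset of $G_r\setminus G_{2r}$. Then $\rho(x_j)\le2r$, and $(x_j,2r)$ is not good. We claim that
\begin{equation}\label{pay}
\int_{B(x_j,4r^{1-\alpha})}(R^+)^q\ge cr^{n-2q+C_1\alpha},\qquad C_1=C_1(n,q).
\end{equation}
If (i) fails, this follows from (\ref{doubling}). If (ii) fails, there is a point $x'\in B(x_j,2r^{1-\alpha})$ which is not tame, and whose curvature radius $\rho'$ satisfies $r^{1+\alpha}\le\rho'\le Cr^{1-\alpha}$. Here we used Lemma \ref{basic}, 5). Since $|\nabla R|\le C\rho^{-3}$, we have $R\ge\frac12(\rho')^{\alpha-2}$ on $B_g(x',c(\rho')^{1+\alpha})$. This ball has volume at least $c(\rho')^{n(1+\alpha)}$, and (\ref{pay}) follows again.

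By the volume bounds, the balls in (\ref{pay}) have multiplicity at most $Cr^{-n\alpha}$. Theorem \ref{morrey} therefore gives
\[
\int_{G_r\setminus G_{2r}}w\le CNr^{n-4}\le Cr^{2q-4-(C_1+n)\alpha}\int_M(R^+)^q.
\]
Since $q>2$, we can fix $\alpha$ so that the exponent is positive. Summing over $r$ we obtain $\int_Mw\le C\int_M(R^++1)^q$.

This bounds $\int_M|Rm|^2$. It also gives $vol(M_h)\le Ch^4\int_M(R^++1)^q$ for every scale $h$. Summation over $h<2s$ completes the proof. \qed

\head{Proof of Theorem B}

Take $\alpha=\frac12$. A point which is not tame has $\rho\ge c(K)$. By Lemma \ref{basic}, 5), there is thus a scale $r_1=r_1(n,Y,K)\le r_0$ such that all pairs $(x,r)$ with $\rho(x)\le r\le r_1$ are good. This means that $G_{r_1}=M$. Theorem \ref{morrey} and (\ref{doubling}) give $\int_{B(x,r)}w\le C(n,Y,K)r^{n-4}$ for $r\le\frac12$. We sum over $h$ as before and use $B_g(x,r)\subset B(x,r)$. \qed

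\head{Proof of the Corollary}

Apply Theorem A with $\tau=T/2$ for $t\ge T/2$. One value of $Y$ serves for all these times. The volume stays bounded, because $R$ is bounded from below. \qed

\section{The Hardy inequality along the Ricci flow}

Fix $1\le p<4$. Constants may now depend on $p$. By Theorem \ref{limit}, 1), there is $c_1=c_1(n,Y)>0$ such that every limit $X$ satisfies
\begin{equation}\label{thick}
vol(B(y,r/2)\cap\{\rho_X\ge2c_1r\})\ge cr^n.
\end{equation}

\begin{lem}\label{step} For each $\theta>0$ there are $\Lambda\ge1$ and $\delta>0$ with the following property. Let $s\le\delta$ be a scale, and let $x\in M_s$ satisfy $R(x)\le\delta s^{-2}$. Put
\[
F=B(x,\Lambda s)\cap M_s,\qquad H=B(x,\Lambda s)\cap\{\rho\ge c_1\Lambda s\},
\]
and $U=B(x,s/\sqrt\delta)\cap\{\rho\ge\delta s\}$. Then all $u\in W^{1,p}(M)$ satisfy
\begin{equation}\label{one}
\int_F\frac{|u|^p}{\rho^p}\le\theta\int_H\frac{|u|^p}{\rho^p}+\frac1\delta\int_U|\nabla u|^p.
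\end{equation}
\end{lem}
\Pf Put $\epsilon=(4-p)/2$ and fix a large $\Lambda\ge1/c_1$. Suppose that there are counterexamples with $\delta_i\to0$. Rescaled to $s_i=1$, they form a static sequence. By Theorem \ref{limit} and (\ref{thick}), for large $i$ we have
\[
vol(F_i)\le C\Lambda^{n-4+\epsilon},\qquad vol(H_i)\ge c\Lambda^n.
\]
Since $\cR$ is connected, there is a compact connected smooth domain $Q\subset\cR$ with $F_i\cup H_i\subset\psi_i(Q)\subset U_i$ for large $i$. Let $\bar u$ be the mean of $u$ over $H_i$. The Poincar\'e inequality of $Q$ gives
\[
\int_{F_i}|u-\bar u|^p\le C_Q\int_{U_i}|\nabla u|^p,
\]
with $C_Q$ independent of $i$. By Lemma \ref{basic}, 5), we have $\rho\le C\Lambda$ on $H_i$. Hence
\[
\int_{F_i}|\bar u|^p\le\frac{vol(F_i)}{vol(H_i)}\int_{H_i}|u|^p\le C\Lambda^{-\epsilon}\int_{H_i}\frac{|u|^p}{\rho^p}.
\]
Here $C$ depends neither on $\Lambda$ nor on the sequence. If $\Lambda$ was chosen large enough, (\ref{one}) holds for large $i$, a contradiction. \qed

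\head{Proof of Theorem C}

The first inequality holds because $|Rm|\le\rho^{-2}$. Put $I=\int_M|u|^p\rho^{-p}<\infty$. We apply Lemma \ref{step}, and decrease $\delta$ so that $\delta\Lambda^2\le\delta_1$. For each scale $s\le\delta$ choose a maximal $\Lambda s$-separated subset of $M_s\cap\{R\le\delta s^{-2}\}$. We add the inequalities (\ref{one}) over all these points and scales.

For fixed $s$, Lemmas \ref{basic} and \ref{vol} show that the sets $H$ have multiplicity at most $C$. On these sets $c_1\Lambda s\le\rho\le C\Lambda s$, so a point occurs for at most $C$ scales. In the same way, the total multiplicity of the sets $U$ is bounded in terms of $n$, $Y$ and $\delta$. A point which lies in no set $F$ satisfies $\rho^{-2}\le C(\delta)(R^++1)$. Hence
\[
I\le C\theta I+C(n,Y,p,\theta)\int_M\big(|\nabla u|^p+(R^++1)^{\frac p2}|u|^p\big).
\]
It remains to choose $\theta$ with $C\theta\le\frac12$. \qed

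\head{Proof of Theorem D}

By [P], the lowest eigenvalue of $-\Delta+\frac R4$ is nondecreasing along the flow, and $T\le n/(8\lambda_0)$. So one value of $Y$ serves for all $t$. Apply Theorem C with $p=2$ and $\tau=t_0$. The maximum principle gives $R^+\le R+\max\{0,-\min R_{g_0}\}$. The remaining multiple of $\int_Mu^2$ is controlled by $\lambda_0\int_Mu^2\le\int_M(|\nabla u|^2+\frac R4u^2)$. \qed

\bigskip
\noindent{\bf\Large Appendices}
\appendix

\section{The convergence of time slices}

For a static sequence and fixed $t<0$ we have $R\ge-o(1)$ on $[t,0]$. By (\ref{scal}), $\int_t^0\int|Ric|^2d\nu_{x_i;t'}dt'\to0$. The following theorem collects what we use from [B3, Section 2] and [B2, Section 9]. It consists of the results on smooth convergence, static limits, integral bounds for the curvature radius, and limits of constant entropy.

\begin{theo}[Bamler]\label{bamler} After passing to a subsequence of a static sequence, there is a connected Ricci flat manifold $(\cR,g_X)$ whose completion $X$ satisfies Theorem \ref{limit}, 1). There are embeddings $\psi_i$ of an exhaustion of $\cR$ into $M_i$ with the following properties.\\
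1) $\psi_i^*g_i(t)\to g_X$ smoothly on compact subsets of $\cR\times(-\infty,0)$. For almost every $t<0$, the $g_i(t)$-distance of $\psi_i(z)$ and $\psi_i(z')$ tends to $d_X(z,z')$.\\
2) For $t<0$, the measures $\psi_i^*\nu_{x_i;t}$ converge to a probability measure on $\cR$.\\
3) If the curvature is uniformly bounded on $B_{g_i(t)}(\psi_i(z),r)$ during a fixed time interval around some $t<0$, then $B(z,r)\subset\cR$.

Moreover, suppose that the pointed Nash entropies of a sequence of flows tend to $-E$ on all scales, and that the regular part of the limit is Ricci flat. Then the limit is a static metric cone with a vertex $y$, and the limit conjugate heat kernel is $(4\pi|t|)^{-n/2}\exp(E-d_X(y,\cdot)^2/4|t|)$.
\end{theo}

\head{Proof of Theorem \ref{limit}}

The volume bounds show that $X$ is proper and that $X\setminus\cR$ has zero capacity. The volume growth is polynomial, so the minimal heat semigroup of $\cR$ preserves mass [GM]. By pseudolocality [P], the smooth convergence extends to $t=0$.

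We use the following estimates from [B1]. The measure $\nu_{y;t}$ has density at most $C|t|^{-n/2}$ and variance at most $C|t|$, and $\int(|\nabla f|^2+R)d\nu_{y;t}\le n/(2|t|)$. If $0<h<1$ has solved the heat equation for a time at least $1$, then $\Psi^{-1}(h)$ is $1$-Lipschitz, where $\Psi$ is the standard Gaussian distribution function.

\head{Part 1} Let $d_i(x_i,y_i)<D$. We claim that for each $t<0$ and $\epsilon>0$ there is a compact $Q\subset\cR$ with $\nu_{y_i;t}(\psi_i(Q))\ge1-\epsilon$ for large $i$.

For $t_0\le-D^2-1$ and a compact domain $Q_0\subset\cR$, let $h_i$ solve the heat equation and equal the indicator function of $\psi_i(Q_0)$ at the time $t_0$. Its integral against a conjugate heat kernel measure is constant in time. If $Q_0$ is large, then $\int h_i\,d\nu_{x_i;-D^2}$ is close to $1$. The measures $\nu_{x_i;-D^2}$ and $\nu_{y_i;-D^2}$ have bounded variance and Wasserstein distance at most $D$. The Lipschitz bound then shows that $\int h_i\,d\nu_{y_i;-D^2}$ is close to $1$ as well. This proves the claim at $t_0$.

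Now let $t_0<t<0$. Since $R\ge-o(1)$, we have $\int_{M_i}h_i\,dvol_{g_i(t)}\le vol(Q_0)+o(1)$. By the maximum principle, $\liminf h_i\circ\psi_i$ is at least the minimal heat flow on $\cR$ of the indicator function of $Q_0$. The latter has integral $vol(Q_0)$. So, for large $Q$ and $i$, the integral of $h_i(\cdot,t)$ outside $\psi_i(Q)$ is as small as we wish. By the density bound, the same is true with respect to $\nu_{y_i;t}$. Since $h_i\le1$ and $\int h_i\,d\nu_{y_i;t}$ is close to $1$, the claim follows.

\head{Part 2} By Part 1 and parabolic regularity, a subsequence of $\psi_i^*\nu_{y_i;t}$ converges smoothly to probability measures $\mu_t=v\,dvol$ on $\cR$. They satisfy $\partial_tv=-\Delta v$ and $\int|\nabla v|^2/v\le n/(2|t|)$. For a $1$-Lipschitz function $\phi$ of bounded support we get
\[
\Big|\frac d{dt}\int\phi\,d\mu_t\Big|\le\sqrt{\frac n{2|t|}}.
\]
The integration by parts is justified because $v$ is bounded and $X\setminus\cR$ has zero capacity. Hence $\mu_t$ converges in the Wasserstein distance $W_1$ as $t\to0$. The variance tends to zero, so the limit is a point mass $\delta_y$, and
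\begin{equation}\label{W}
W_1(\mu_t,\delta_y)\le\sqrt{2n|t|}.
\end{equation}
We call $y$ the limit of $y_i$. For $z\in\cR$, the limit of $\psi_i(z)$ is $z$, by the smooth convergence up to $t=0$.

Let $y_i'$ be a second such sequence, with limit $y'$. Part 1, the variance bound and Theorem \ref{bamler}, 1) give $D_s(y_i,y_i')\to W_1(\mu_{-s^2},\mu'_{-s^2})$ for almost every $s>0$. By (\ref{W}), this limit differs from $d_X(y,y')$ by at most $2\sqrt{2n}\,s$. Since $D_s$ is monotone in $s$, (\ref{d}) implies that $d_i(y_i,y_i')\to d_X(y,y')$.

Thus every bounded sequence subconverges, distances converge, and a dense subset of $X$ consists of limits. This proves the Gromov--Hausdorff convergence and 2).

\head{Part 3} Suppose that $y_i\to y$ and $\inf\rho(y_i)>0$. For small $|t|$, the measure $\nu_{y_i;t}$ has most of its mass within $g_i(t)$-distance $C\sqrt{|t|}$ of $y_i$ [B1, Section 9]. By Part 1 and (\ref{W}) we find $z\in\cR$ within $C\sqrt{|t|}$ of $y$ such that, along a subsequence, $\psi_i(z)$ is within $C\sqrt{|t|}$ of $y_i$. Theorem \ref{bamler}, 3) gives $y\in\cR$. Letting $t\to0$, we see that the $g_i(0)$-distance of $y_i$ and $\psi_i(y)$ tends to zero.

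Conversely, if $y\in\cR$, then Lemma \ref{basic}, 5), applied to $y_i$ and $\psi_i(y)$, bounds $\rho(y_i)$ from below. Thus $\rho(y_i)\to0$ exactly when $y$ is singular. The smooth convergence on $\cR\times(-\infty,0]$ and the Lipschitz property of $\rho$ now give 3).

Finally, by Part 1 the flows based at $y_i$ have the limit $X$, with conjugate heat kernel measures $\mu_t$. So 4) follows from the last statement of Theorem \ref{bamler}. \qed

\section{The refined Kato inequality}

The following is the inequality of [BKN], with an error term for metrics which are not Einstein.

\begin{lem}\label{kato} There are $\gamma\in(0,\frac12)$ and $C$, depending only on $n$, such that
\[
|\nabla|Rm||^2\le(1-\gamma)|\nabla Rm|^2+C|\nabla Ric|^2
\]
wherever $Rm\ne0$.
\end{lem}
\Pf Consider the tensors $T_{abcde}$ which are algebraic curvature tensors in the last four indices and satisfy the second Bianchi identity. Let ${\mathcal K}$ be the subspace on which the Ricci contraction in the last four indices vanishes. For a unit curvature tensor $S$, the covector $\langle T,S\rangle$ has norm at most $|T|$, with equality only if $T=\xi\otimes S$.

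Suppose that $\xi\otimes S\in{\mathcal K}$ with $\xi\ne0$. Then $S$ is trace free, and
\[
\xi_aS_{bcde}+\xi_bS_{cade}+\xi_cS_{abde}=0.
\]
Tracing over $a$ and $d$ shows that the contraction of $S$ with $\xi$ vanishes. Contracting the identity with $\xi^a$ then gives $S=0$, which is absurd.

By compactness, $|\langle T,S\rangle|^2\le(1-2\gamma)|T|^2$ for all $T\in{\mathcal K}$ and all unit $S$, with some $\gamma(n)>0$. Write $\nabla Rm=T+T'$ with $T\in{\mathcal K}$ and $T'\perp{\mathcal K}$. Then $|T'|\le C|\nabla Ric|$. The lemma follows from Young's inequality with $S=Rm/|Rm|$. \qed

\begin{thebibliography}{BKN}
\bibitem[B1]{B1} R. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[B2]{B2} R. Bamler, {\it Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).
\bibitem[B3]{B3} R. Bamler, {\it Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
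\bibitem[B4]{B4} R. Bamler, {\it Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
\bibitem[BZ]{BZ} R. Bamler and Q. S. Zhang, {\it Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).
\bibitem[BKN]{BKN} S. Bando, A. Kasue and H. Nakajima, {\it On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem[BK]{BK} P. Buser and H. Karcher, {\it Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).
\bibitem[CN1]{CN1} J. Cheeger and A. Naber, {\it Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).
\bibitem[CN2]{CN2} J. Cheeger and A. Naber, {\it Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[CW]{CW} X. Chen and B. Wang, {\it Space of Ricci flows (II), Part B: Weak compactness of the flows}, J. Differential Geom. 116 (2020).
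\bibitem[FL]{FL} H. Fang and Y. Li, {\it On the structure of noncollapsed Ricci flow limit spaces}, preprint, 2025.
\bibitem[GM]{GM} A. Grigor'yan and J. Masamune, {\it Parabolicity and stochastic completeness of manifolds in terms of the Green formula}, J. Math. Pures Appl. 100 (2013).
\bibitem[JN]{JN} W. Jiang and A. Naber, {\it $L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem[KZ]{KZ} P. Koskela and X. Zhong, {\it Hardy's inequality and the boundary size}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem[O1]{O1} OpenAI, {\it Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint, github.com/openai/math, 2026.
\bibitem[O2]{O2} OpenAI, {\it A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint, github.com/openai/math, 2026.
\bibitem[P]{P} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
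\bibitem[ST]{ST} N. Sesum and G. Tian, {\it Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).
\bibitem[S]{S} M. Simon, {\it Some integral curvature estimates for the Ricci flow in four dimensions}, Comm. Anal. Geom. 28 (2020).
\bibitem[Ye]{Ye} R. Ye, {\it The logarithmic Sobolev inequality along the Ricci flow}, arXiv:0707.2424.
\bibitem[Z]{Z} Q. S. Zhang, {\it A uniform Sobolev inequality under Ricci flow}, Int. Math. Res. Not. (2007), and erratum.
\end{thebibliography}
\end{document}
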